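\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}

\title{On Limiting Absorption and Anomalous Localized Resonance\\ for Generic Bodies in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the Helmholtz equation for a smooth body whose material parameter tends to the critical value $-1$ as the absorption vanishes. Kettunen, Lassas and Ola showed that in dimensions $d\ge3$ the fields converge, and no anomalous localized resonance (ALR) occurs, if the interfaces are strictly convex. We determine the behaviour for an open and dense set of smooth bodies in $\R^3$, of any topology and at every positive frequency. The fields always converge off the interfaces, and the dissipated power always has a finite limit, so these bodies do not cloak a source by ALR. Within this set strict convexity is necessary as well as sufficient for the absence of ALR: if it fails, almost every point source, however distant, makes the $H^1$-norm grow exactly like the inverse square root of the absorption. The same results hold in all dimensions $d\geq3$ under a dynamical condition, which we verify for tori. The main geometric step is that the flow of asymptotic lines is Morse--Smale for a $C^\infty$-dense set of closed surfaces.
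\end{abstract}

\section{Introduction and statement of main results}

Let $G\subset\R^d$, $d\ge3$, be a bounded open set with $C^\infty$ boundary $\Gamma$ and exterior unit normal $\nu$. The model case is a layer $G=\Omega\setminus\overline D$ around a core $D$, but the topology of $G$ is arbitrary. For $k\ge0$, $b\in\R$ and $f\in\mathcal E'(\R^d\setminus\overline G)$ we consider
\begin{equation}\label{eq}
\nabla\cdot(a_\eta\nabla u)+k^2mu=f,\qquad
(a_\eta,m)=\begin{cases}(1,1)&\text{in }\R^d\setminus\overline G,\\ (-1+\eta,b)&\text{in }G,\end{cases}
\end{equation}
with the radiation condition
\begin{equation}\label{rad}
(\p_r-ik)u=o(|x|^{(1-d)/2})\ \text{ if }k>0,\qquad u=O(|x|^{2-d})\ \text{ if }k=0 .
\end{equation}
The value $b=1$ models a metal and $b=-1$ a double negative material. With the convention \eqref{rad} the material absorbs when $\im\eta<0$. We fix $0<c_0\le1$, and all limits $\eta\to0$ are taken in the sector
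\[
S=\{\eta\in\mathbb C:\ 0<|\eta|\le1/2,\ \im\eta\le-c_0|\eta|\}.
\]
For $\eta\in S$ the problem has a unique solution $u_\eta$. If $k>0$ we make no spectral assumptions. In the quasi-static case we assume throughout:
\begin{itemize}
\item[\bf(A)] If $k=0$, the problem with $\eta=0$ and $f=0$ has no nonzero solution that is smooth up to $\Gamma$ from both sides.
\end{itemize}
The first two notions below are from \cite{KLO}. The third is from \cite{ACKLM}, and it is necessary for cloaking by anomalous localized resonance.

\begin{definition}
For a fixed source $f$, and as $\eta\to0$, we say that
\begin{enumerate}
\item {\em w-ALR} occurs if $\limsup\|u_\eta\|_{H^1(G)}=\infty$;
\item {\em ALR} occurs if $\liminf|\eta|^{1/2}\|u_\eta\|_{H^1(G)}>0$;
\item {\em weak CALR} occurs if $\limsup|\eta|^{1/2}\|u_\eta\|_{H^1(G)}=\infty$.
\end{enumerate}
\end{definition}

Cloaking by ALR was found for a planar annulus by Milton and Nicorovici \cite{MN}, and it was related to the Neumann--Poincar\'e operator in \cite{ACKLM}. For $d\ge3$, Kettunen, Lassas and Ola \cite{KLO}, building on \cite{O}, proved that the fields converge in $H^1$ when both interfaces of a layer are strictly convex. They also showed that a flat piece of interface produces w-ALR when $b=-1$. Nguyen \cite{Ng} extended the first result to any number of strictly convex interfaces of finite smoothness, as a case of a general criterion which compares the coefficients with their reflections. Self-adjoint realizations of the limit problem are studied in \cite{CPP}.

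Ando, Kang, Miyanishi and Nakazawa \cite{AKMN} excluded quasi-static cloaking for strictly convex bodies in $\R^3$ by a spectral argument. They found numerically that a torus behaves differently, and asked whether cloaking can occur on non-convex bodies, and on tori in particular.

Strict convexity makes a certain operator on $\Gamma$ elliptic. In $\R^3$ ellipticity is lost as soon as the Gauss curvature fails to be positive at one point, and this is the case we treat. Interfaces are given the $C^\infty$ topology of embeddings, and strictly convex means that the second fundamental form is definite.

\begin{theorem}\label{main}
Let $d=3$. There is an open and dense set of interfaces $\Gamma$ for which the following hold, for all $k$, $b$ and $f$ as above.
\begin{enumerate}
\item[(i)] There is a solution $u_0$ of the transmission problem with $\eta=0$ such that $u_\eta-u_0\to0$ in $C^\infty(\R^d\setminus\Gamma)$. The traces on $\Gamma$ converge in $H^s(\Gamma)$ for all $s<-1/2$.
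\item[(ii)] The dissipated power has a finite limit
\[
E(f)=\lim_{\eta\to0}|\im\eta|\int_G|\nabla u_\eta|^2\,dx ,
\]
and weak CALR does not occur.
\item[(iii)] If $E(f)=0$, then $u_0$ is smooth up to $\Gamma$ from both sides and $u_\eta-u_0\to0$ in $H^1_{\rm loc}(\R^d)$. If $E(f)>0$, then $\|u_\eta\|_{H^1(G)}\asymp|\eta|^{-1/2}$. Thus w-ALR and ALR are equivalent.
\item[(iv)] If every component of $\Gamma$ is strictly convex, then $E(f)=0$ for all $f$. Otherwise there is a solution $v$ of $(\Delta+k^2)v=0$ in $\R^d\setminus\overline G$, vanishing identically on no component, such that $E(f)>0$ whenever $f(v)\ne0$. In particular ALR then occurs for $f=\delta_z$ for almost every $z\in\R^d\setminus\overline G$.
\end{enumerate}
\end{theorem}

The limit $u_0$ is characterized by a radiation condition on the interface; see Proposition \ref{lap}. Theorem \ref{main} combines an analytic and a geometric result. Let $L=d\nu$ be the shape operator, and on $T^*\Gamma\setminus0$ put
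\begin{equation}\label{symbol}
p(x,\xi)=\operatorname{tr}L_x-\frac{L_x\xi\cdot\xi}{|\xi|^2},\qquad \Sigma=p^{-1}(0).
\end{equation}
We write $H_p$ for the Hamilton field of $p$. The following notion is that of \cite{CdV}.

\begin{definition}
An {\em escape function} for $\Gamma$ is a real $q\in C^\infty(T^*\Gamma\setminus0)$, homogeneous of degree one, such that $H_pq>0$ on $\Sigma$.
\end{definition}

\begin{theorem}\label{analytic}
Let $d\ge3$ and assume that $\Gamma$ has an escape function. Then (i)--(iii) hold, and (iv) holds with strict convexity replaced by the condition $\Sigma=\emptyset$.
\end{theorem}

\begin{theorem}\label{generic}
The closed surfaces in $\R^3$ which have an escape function form an open and dense set in the $C^\infty$ topology.
\end{theorem}

For $d=3$, $p(x,\xi)$ is the normal curvature in the direction $\ker\xi$. So $\Sigma=\emptyset$ exactly when all components of $\Gamma$ are strictly convex, and Theorem \ref{main} follows. Theorem \ref{analytic} is proved in Sections 4 and 5, and Theorem \ref{generic} in Section 6.

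\medskip
We add three comments. First, the Appendix gives an explicit escape function for every torus of revolution in $\R^3$ with strictly convex cross section. Such a torus exhibits ALR but not weak CALR. This answers the question of \cite{AKMN} for tori, under the injectivity assumption which that paper makes in the convex case.

Secondly, some condition on $\Gamma$ is to be expected. For a flat piece of interface, $b=-1$ and a slightly different absorption term, Nguyen \cite{Ng} showed that the field can be unbounded off $\Gamma$. We make no claim of genericity for $d\geq4$. Limit fields of infinite energy are also known at conical tips \cite{BCR}; here they arise on smooth interfaces.

Finally, the methods have the following sources. Operators of order zero with escape functions come from the theory of internal waves, in the work of Colin de Verdi\`ere and Saint-Raymond \cite{CS,CdV} and of Dyatlov and Zworski \cite{DZ}. Frantz and Wrochna \cite{FW} allow a damping term of positive order. The three commutator arguments in Section 4 are variants of the radial estimates in these papers, and we prove them in the form needed here. Structural stability of asymptotic lines was studied by Garcia, Gutierrez and Sotomayor \cite{GGS}, but we know of no earlier $C^\infty$ density theorem. The density theorems of Peixoto \cite{Pe} and Giroux \cite{Gi} do not apply, since only the surface may be perturbed, and not the symbol $p$ itself. The new ingredient is Lemma \ref{push}, which moves one family of asymptotic lines in a prescribed way and leaves the holonomy of the other family unchanged.

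\section{Layer potentials and Poisson operators}

We write $\|\cdot\|_s$ for the norm of $H^s(\Gamma)$, and $\ip{\cdot}{\cdot}$ for the $L^2(\Gamma)$ product, linear in the first variable. For the standard facts on Poisson operators used below see \cite{BdM,T}.

Let $t$ be the signed distance to $\Gamma$, positive outside $G$, and let $N_\pm=\{0<\pm t<\ell\}$. We take $\ell$ so small that these are smooth collars whose first Dirichlet eigenvalues exceed $k^2(1+2|b|)+1$. Put $\kappa_\eta=k^2b/(-1+\eta)$. Let $K_+\phi$ solve $(\Delta+k^2)w=0$ in $N_+$, and let $K^\eta_-\phi$ solve $(\Delta+\kappa_\eta)w=0$ in $N_-$, with $w=\phi$ on $\Gamma$ and $w=0$ on the rest of the boundary. Set
\[
\Lambda_+\phi=-\p_\nu K_+\phi,\qquad\Lambda_-^\eta\phi=\p_\nu K_-^\eta\phi,\qquad K_-=K^0_-,\qquad\Lambda_-=\Lambda_-^0 .
\]
The operators $K_\pm$ map $H^s(\Gamma)$ to $H^{s+1/2}(N_\pm)$ for all $s$. The Cauchy data of $K_\pm\phi$ on $\{t=\tau\}$ converge in $\cD'(\Gamma)$ to $(\phi,\mp\Lambda_\pm\phi)$ as $\tau\to\pm0$.

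The operators $\Lambda_\pm$ are classical pseudodifferential operators. They are symmetric and commute with complex conjugation. Moreover $\Lambda_\pm-\sqrt{-\Delta_\Gamma}$ has order zero and principal symbol $\pm p/2$; see \cite[Ch.~12, Appendix C]{T}. The wave numbers affect only terms of order $\le-1$, and the far boundary of the collar only smoothing terms. Hence
\[
P:=\Lambda_+-\Lambda_-\in\Psi^0(\Gamma)
\]
is real and self-adjoint, with principal symbol $p$.

If $\Delta_D$ is the Dirichlet Laplacian of $N_-$, then $K_-^\eta-K_-=(\kappa_\eta-\kappa_0)(-\Delta_D-\kappa_\eta)^{-1}K_-$. Therefore
\begin{equation}\label{Keta}
\|K_-^\eta-K_-\|_{H^{-3/4}(\Gamma)\to H^1(N_-)}+\|\Lambda^\eta_--\Lambda_-\|_{L^2\to L^2}\le C|\eta| ,
\end{equation}
and we can write
\begin{equation}\label{Peta}
P_\eta:=\Lambda_+-(1-\eta)\Lambda^\eta_-=P+\eta Q_\eta,\qquad\|Q_\eta-\Lambda_-\|_{L^2\to L^2}\le C .
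\end{equation}

Suppose that $u$ satisfies \eqref{eq} off $\Gamma$, satisfies \eqref{rad}, and has one-sided Cauchy data in $\cD'(\Gamma)$. On each side Green's formula represents $u$ as a volume potential of the source plus single and double layer potentials of the Cauchy data. We use two consequences.
\begin{itemize}
\item[(R1)] Suppose that $\eta_j\to0$, the sources converge in $C_c^\infty(\R^d\setminus\Gamma)$, and the Cauchy data converge in some Sobolev space. Then the fields converge in $C^\infty(\R^d\setminus\Gamma)$, and the limit satisfies \eqref{rad}.
\item[(R2)] Suppose that $f=0$ and that the Cauchy data from one side vanish on a component of $\Gamma$. Then $u$ vanishes in the adjacent component of $\R^d\setminus\Gamma$ on that side, since its extension by zero is analytic. So a solution of the homogeneous transmission problem which vanishes in one component of $\R^d\setminus\Gamma$ vanishes everywhere.
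\end{itemize}

\section{Reduction to the boundary}

We subtract from $u_\eta$ a cut-off free space solution for $f$, supported in $\R^d\setminus\overline G$ and independent of $\eta$. This makes $f$ smooth, and it does not change $f(v)$ when $(\Delta+k^2)v=0$. It is convenient to allow the more general data $f\in C_c^\infty(\R^d\setminus\Gamma)$, $g\in C^\infty(\Gamma)$, and to consider
\begin{equation}\label{trans}
\nabla\cdot(a_\eta\nabla u)+k^2mu=f\ \text{ off }\Gamma,\qquad u_+=u_-=:\phi,\qquad\p_\nu u_++(1-\eta)\p_\nu u_-=g,
\end{equation}
always with \eqref{rad}. The subscripts denote traces from $N_\pm$.

Let $\cR(u)=\im\int_{|x|=R}\bar u\,\p_ru\,dS$, with $R$ large. Then $\cR(u)\ge0$. If $k>0$ and $\cR(u)=0$, then $u$ vanishes near infinity by Rellich's lemma. For $\eta\in S$ and $u\in H^1_{\rm loc}$, Green's formula gives
\begin{equation}\label{flux}
|\im\eta|\int_G|\nabla u|^2\,dx+\cR(u)=\im\int f\bar u\,dx+\im\ip g\phi .
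\end{equation}
The two values of $a_\eta$ lie in an open half plane whose boundary passes through $0$. So the problem is Fredholm of index zero in $H^1_{\rm loc}$. If $f=g=0$, then $u$ vanishes in the unbounded component of $\R^d\setminus\Gamma$. For $k>0$ this follows from $\cR(u)=0$, and for $k=0$ from $\nabla u=0$ in $G$, which gives $\p_\nu u_+=0$. By (R2) the problem is uniquely solvable for $\eta\in S$.

Fix a real $\zeta\in C_c^\infty(\{|t|<\ell\})$ equal to $1$ near $\Gamma$, and a compact neighbourhood $Y$ of $\operatorname{supp}\nabla\zeta$ disjoint from $\Gamma$. Then
\begin{equation}\label{split}
\zeta u=K_+\phi+w_+\ \text{ in }N_+,\qquad\zeta u=K_-^\eta\phi+w_-\ \text{ in }N_- .
\end{equation}
Here $w_\pm\in C^\infty(\overline{N}_\pm)$ solve the respective Helmholtz equations with zero boundary values and right-hand side $\zeta f/a_\eta+[\Delta,\zeta]u$. The last condition in \eqref{trans} becomes
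\begin{equation}\label{bdry}
P_\eta\phi=F:=\p_\nu w_++(1-\eta)\p_\nu w_--g\in C^\infty(\Gamma).
\end{equation}
By elliptic regularity we have, uniformly in $\eta$,
\begin{equation}\label{Fbound}
\|\p_\nu w_\pm\|_2+\|F\|_2\le C\big(\|f\|_{H^2}+\|g\|_2+\|u\|_{L^2(Y)}\big).
\end{equation}
For $\eta\neq0$ the operator $P_\eta$ is elliptic, so $\phi$ is smooth.

For $\eta=0$, a \emph{solution} of \eqref{trans} will mean a function $u\in C^\infty(\R^d\setminus\Gamma)$ which satisfies the equation off $\Gamma$ and \eqref{rad}, and for which \eqref{split} and \eqref{bdry} hold with some $\phi\in\cD'(\Gamma)$. The transmission conditions then hold in $\cD'(\Gamma)$. Since $P\phi$ is smooth, $\ip{P\phi}\phi$ is defined. It need not be real.

\begin{lemma}\label{flux0}
Every solution of \eqref{trans} with $\eta=0$ satisfies
\[
-\im\ip{P\phi}\phi+\cR(u)=\im\int f\bar u\,dx+\im\ip g\phi .
\]
\end{lemma}

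\begin{proof}
Choose $\tau>0$ with $\zeta=1$ and $f=0$ near $\{|t|\le\tau\}$. Let $\phi_j$ be smooth and tend to $\phi$ in a Sobolev space. Apply Green's formula to $K_\pm\phi_j+w_\pm$ in $\{0<\pm t<\tau\}$. Since $\ip{\Lambda_\pm\phi_j}{\phi_j}$ is real, we get in the limit
\[
\im\int_{t=\pm\tau}\bar u\,\p_tu\,dS=\im\ip{\p_\nu w_\pm}\phi .
\]
Green's formula in $\{|t|>\tau\}$ now gives $\im\int f\bar u=\cR(u)-\im\ip{\p_\nu w_++\p_\nu w_-}\phi$. The claim follows from \eqref{bdry}.
\end{proof}

\section{Absence of weak CALR}

In this section and the next, $q$ is an escape function and $\sigma=q/|\xi|$. Choose $\sigma_0>0$ and a conic neighbourhood $V$ of $\Sigma$ on which $H_pq-\sigma_0\big|H_p|\xi|\big|\ge c>0$. Then $q+\tau|\xi|$ is an escape function for $|\tau|\le\sigma_0$, and $H_p\sigma>0$ on $V\cap\{|\sigma|\le\sigma_0\}$.

Let $\chi_0\in C^\infty(\R)$ be nonincreasing, equal to $1$ on $(-\infty,-\sigma_0/2]$ and supported in $(-\infty,0)$. Put $\chi=\chi_0(\sigma)$. Let $r>0$ be smooth, homogeneous of degree one, and equal to $q+\sigma_0|\xi|$ where $\sigma\ge-\sigma_0/2$. At each point of $V$ we have $\chi=1$ or $H_pr\ge c$. Thus, with positive constants,
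\begin{equation}\label{star}
H_p\chi\le0\ \text{ on }V,\qquad H_pr+C(\chi^2+p^2)\ge c\ \text{ everywhere}.
\end{equation}

We fix a quantization $\Op$ which takes real symbols to symmetric operators and has $\Op(1)=I$. Homogeneous symbols are smoothed near $\xi=0$, keeping $r$ positive. Put $X=\Op(\chi)$. If $A=\Op(a)$ with $a$ real, then $i[P,A]$ has principal symbol $H_pa$, and for smooth $\phi$
\begin{equation}\label{comm}
\ip{i[P,A]\phi}\phi=2\im\ip{P\phi}{A\phi}.
\end{equation}
We repeatedly use the sharp G\aa rding inequality: an operator $B$ of order $\mu$ with nonnegative principal symbol satisfies $\re\ip{B\phi}\phi\ge-C\|\phi\|^2_{(\mu-1)/2}$. The constant is uniform for bounded families.

\begin{proposition}\label{apriori}
Let $0<\epsilon<1/4$. For all $\eta\in S$ and $\phi\in C^\infty(\Gamma)$,
\[
\|X\phi\|_{-1/4}^2+\|\phi\|^2_{-1/2-\epsilon}+|\eta|\,\|\phi\|^2_{1/2}\le C_\epsilon\big(\|P_\eta\phi\|_2^2+\|\phi\|^2_{-3/4}\big).
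\]
\end{proposition}

\begin{proof}
Let $F=P_\eta\phi$. By \eqref{Peta}, $\im\ip F\phi=\im\eta\,\ip{\Lambda_-\phi}\phi+O(|\eta|\|\phi\|_0^2)$. G\aa rding's inequality for $\Lambda_-$ and interpolation give the bound for $|\eta|\|\phi\|^2_{1/2}$.

Next let $a=\chi^2|q|^{1/2}+r^{-2\epsilon}$ and $A=\Op(a)$. The symbol $a$ is nonnegative and of order $1/2$. Since $q<0$ on $\operatorname{supp}\chi$, \eqref{star} gives
\[
-H_p(\chi^2|q|^{1/2})\ge(c\chi^2-Cp^2)|\xi|^{-1/2},\qquad
-H_pr^{-2\epsilon}\ge\big(c-C(\chi^2+p^2)\big)|\xi|^{-1-2\epsilon}.
\]
So for some $C_0$ and all large $|\xi|$,
\[
-H_pa+C_0p^2|\xi|^{-1/2}\ge c\big(\chi^2|\xi|^{-1/2}+|\xi|^{-1-2\epsilon}\big).
\]
With $T=\Op(C_0p|\xi|^{-1/2})$, the sharp G\aa rding inequality and \eqref{comm} yield
\[
c\big(\|X\phi\|^2_{-1/4}+\|\phi\|^2_{-1/2-\epsilon}\big)\le-2\im\ip{P\phi}{A\phi}+\re\ip{P\phi}{T\phi}+C\|\phi\|^2_{-3/4}.
\]
Insert $P\phi=F-\eta Q_\eta\phi$. The terms containing $F$ are at most $C\|F\|_2\|\phi\|_{-3/4}$. The terms containing $\eta$ are $O(|\eta|\|\phi\|^2_{1/2})$, apart from
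\[
2\im\big(\eta\ip{A\Lambda_-\phi}\phi\big)=2\im\eta\,\re\ip{A\Lambda_-\phi}\phi+2\re\eta\,\im\ip{A\Lambda_-\phi}\phi .
\]
The operator $A\Lambda_-$ has order $3/2$ and nonnegative principal symbol, and $\im\eta<0$. So this expression is at most $C|\eta|\|\phi\|^2_{1/4}$. The first part of the proof now gives the result.
\end{proof}

The next lemma holds for any escape function. It also holds for $-P$, which has the escape function $-q$.

\begin{lemma}\label{reg}
If $\phi\in H^{-1/4}(\Gamma)$ and $\WF(P\phi)\cap\{q<0\}=\emptyset$, then $\WF(\phi)\cap\{q<0\}=\emptyset$.
\end{lemma}

\begin{proof}
Assume that $\phi$ is microlocally in $H^s$ on $\{q<0\}$, with $s\ge-1/4$. We show that it is in $H^{s+1/2}$ at a given point of this set. After decreasing $\sigma_0$ we have $\chi=1$ near that point.

Apply to $\phi$ a microlocal cutoff which is supported in $\{q<0\}$ and equals the identity near $\operatorname{supp}\chi$. We may then assume that $\phi\in H^s$, that $P\phi\in H^{s+1}$, and that $\WF(P\phi)$ misses the support of a symbol $\tilde\chi$ of degree zero which equals $1$ near $\operatorname{supp}\chi$. We take $\tilde\chi$ supported in $\{q<0\}$. For $0<h<1$ put
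\[
e_h=|q|^{s+1/2}(1+h|q|)^{-1/2},\qquad a_h=\chi^2|q|e_h^2 .
\]
The derivative of $\tau^{2s+2}/(1+h\tau)$ is at least $\frac12\tau^{2s+1}/(1+h\tau)$. So \eqref{star} gives, uniformly in $h$,
\[
-H_pa_h+Cp^2\tilde\chi^2e_h^2\ge c\chi^2e_h^2 .
\]
These symbols are bounded in $S^{2s+1}$. By the sharp G\aa rding inequality and \eqref{comm},
\[
c\|\Op(\chi e_h)\phi\|_0^2\le2|\ip{\Op(a_h)P\phi}\phi|+C\|\Op(\tilde\chi e_h)P\phi\|_0^2+C\|\phi\|_s^2 .
\]
For fixed $h$ the symbols $a_h$ and $\chi e_h$ have orders $2s+1$ and $s$. So Friedrichs mollifiers extend this inequality from smooth functions to our $\phi$. The right side is bounded as $h\to0$, which proves the claim. The lemma follows by induction on $s$.
\end{proof}

We call $\phi$ \emph{admissible} if $\phi\in H^{-3/4}(\Gamma)$ and $X\phi\in H^{-1/4}(\Gamma)$. A solution of \eqref{trans} with $\eta=0$ is admissible if its trace is.

\begin{lemma}\label{smooth}
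If $\phi$ is admissible, $P\phi\in C^\infty(\Gamma)$ and $\im\ip{P\phi}\phi\ge0$, then $\phi\in C^\infty(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R)$ be real and equal to $1$ near $0$. Put
\[
j_h=r^{-1/4}\psi(hr),\qquad J_h=\Op(j_h),\qquad g_h=\int_0^r\tau^{-1/2}\psi(h\tau)^2\,d\tau .
\]
The symbols $j_h$ and $g_h$ are bounded in $S^{-1/4}$ and $S^{1/2}$. For large $|\xi|$, $g_h$ equals a constant $c_h>0$. So $\Op(g_h)-c_h$ is smoothing, and \eqref{comm} applies to it for every distribution $\phi$. This gives
\[
\ip{i[P,\Op(g_h)]\phi}\phi=2\im\ip{\Op(g_h)P\phi}\phi-2c_h\im\ip{P\phi}\phi\le C .
\]
The commutator has symbol $j_h^2H_pr$ modulo a bounded set in $S^{-3/2}$. By \eqref{star} and the sharp G\aa rding inequality,
\[
c\|J_h\phi\|_0^2\le C+C\big(\|J_hX\phi\|_0^2+\|J_hP\phi\|_0^2+\|\phi\|^2_{-3/4}\big).
\]
The right side is bounded as $h\to0$, so $\phi\in H^{-1/4}$. Now apply Lemma \ref{reg} to the pairs $(P,q-\sigma_0|\xi|)$ and $(-P,-q)$.
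\end{proof}

\begin{proposition}\label{lap}
For all data $f,g$ the problem \eqref{trans} with $\eta=0$ has a unique admissible solution $u_0$. As $\eta\to0$ we have $u_\eta\to u_0$ in $C^\infty(\R^d\setminus\Gamma)$ and $\phi_\eta\to\phi_0$ in $H^s(\Gamma)$ for all $s<-1/2$. Moreover
\begin{equation}\label{power}
|\im\eta|\int_G|\nabla u_\eta|^2\,dx\longrightarrow-\im\ip{P\phi_0}{\phi_0}.
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be an admissible solution with $f=g=0$. Lemma \ref{flux0} gives $\im\ip{P\phi}\phi=\cR(u)\ge0$, so $\phi$ is smooth by Lemma \ref{smooth}. Then $\ip{P\phi}\phi$ is real and $\cR(u)=0$. Hence $u=0$, by Rellich's lemma and (R2) if $k>0$, and by (A) if $k=0$. This proves uniqueness.

Put $M(u)=\|\phi\|_{-3/4}+\|u\|_{L^2(Y)}$. Suppose that $u_j$ solves \eqref{trans} with $\eta_j\to0$ and data $\lambda_j(f,g)$, where $\lambda_j\to\lambda$, and that $M(u_j)$ is bounded. By \eqref{Fbound} the three quantities on the left in Proposition \ref{apriori} are bounded. Along a subsequence, therefore, $\phi_j$ converges to an admissible $\phi$ in every $H^s$ with $s<-1/2$.

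By \eqref{split}, \eqref{Fbound} and \eqref{trans}, both normal derivatives of $u_j$ are bounded in $H^{-7/4}$. So by (R1) a further subsequence converges in $C^\infty(\R^d\setminus\Gamma)$ to a function $u$ satisfying \eqref{rad}. The identities \eqref{split} pass to the limit by \eqref{Keta}. So does \eqref{bdry}, because $\|\eta_jQ_{\eta_j}\phi_j\|_{-1/2}=O(|\eta_j|^{1/2})$. Thus $u$ is an admissible solution with data $\lambda(f,g)$, and $M(u_j)\to M(u)$.

If $M(u_{\eta_j})\to\infty$, this applies to $u_{\eta_j}/M(u_{\eta_j})$ with $\lambda=0$, and contradicts uniqueness. So $M(u_\eta)$ is bounded. The case $\lambda_j=1$ now gives existence, and with uniqueness it gives convergence of the whole family. Finally \eqref{power} follows by comparing \eqref{flux} with Lemma \ref{flux0}.
\end{proof}

\begin{proof}[Proof of (i)--(iii) in Theorem \ref{analytic}]
Proposition \ref{lap} gives (i) and shows that $E(f)=-\im\ip{P\phi_0}{\phi_0}$. Since $u_\eta$ converges on compact subsets of $G$, Poincar\'e's inequality gives $\|u_\eta\|_{H^1(G)}\le C(1+\|\nabla u_\eta\|_{L^2(G)})$. This proves (ii), and also (iii) when $E(f)>0$.

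If $E(f)=0$, then $\phi_0$ is smooth by Lemma \ref{smooth}, so $u_0$ is smooth up to $\Gamma$. The difference $e=u_\eta-u_0\in H^1_{\rm loc}$ satisfies $\nabla\cdot(a_\eta\nabla e)+k^2me=-\eta\nabla\cdot(1_G\nabla u_0)$. As in \eqref{flux} we obtain
\[
c_0\|\nabla e\|^2_{L^2(G)}\le\Big|\int_G\nabla u_0\cdot\nabla\bar e\,dx\Big| .
\]
So $\nabla e$ is bounded in $L^2(G)$. It tends to zero locally, hence weakly, and then strongly by the same inequality. Thus $e\to0$ in $H^1(G)$, and $\phi_\eta\to\phi_0$ in $H^{1/2}(\Gamma)$. Convergence on the outer side of $\Gamma$ follows from \eqref{split}.
\end{proof}

\section{Presence of ALR}

If $\Sigma=\emptyset$, then $P$ is elliptic, $\phi_0$ is smooth and $E(f)=0$. It remains to prove (iv) when $\Sigma\ne\emptyset$. We use the following theorem of Duistermaat and H\"ormander \cite[Theorem 26.1.5]{Ho}. Let $I$ be a compact interval of a null bicharacteristic of $p$ which projects injectively to the cosphere bundle. Then there is $\psi\in H^1(\Gamma)$ such that $\WF(\psi)$ is the cone generated by $I$ and $\WF(P\psi)$ is the cone generated by its end points.

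\begin{lemma}\label{nonhypo}
If $\Sigma\ne\emptyset$, there is a real $\phi\in\cD'(\Gamma)\setminus C^\infty(\Gamma)$ with $P\phi\in C^\infty(\Gamma)$.
\end{lemma}

\begin{proof}
Suppose not. As $P$ is real, every distribution $\phi$ with $P\phi$ smooth is then smooth. We have $H_pq+Cp^2\ge c$, so \eqref{comm} with $A=\Op(q)$ gives
\[
\|\phi\|_0\le C(\|P\phi\|_1+\|\phi\|_{-1/2}),\qquad\phi\in C^\infty(\Gamma).
\]
Hence the kernel $\mathcal N\subset C^\infty$ of $P$ in $\cD'$ has finite dimension, and $\|\phi\|_0\le C\|P\phi\|_1$ for smooth $\phi\perp\mathcal N$. By the Hahn--Banach theorem $P(C^\infty)$ is dense in $\{F\in H^1:F\perp\mathcal N\}$. So every $F\in H^1$ belongs to $P(L^2)+C^\infty$.

Next, $q$ has a zero $z_0\in\Sigma$. Otherwise $\{p=0,\ |q|=1\}$ would be a nonempty compact manifold of dimension $2d-4>0$. It would be a symplectic submanifold of $T^*\Gamma$, since $H_pq\ne0$ on it. The symplectic form is exact, so this contradicts Stokes' theorem.

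Since $H_p\sigma(z_0)>0$, a short bicharacteristic interval $I$ about $z_0$ projects injectively. Its end points $z_\pm$ satisfy $\pm\sigma(z_\pm)\geq\tau$ for some $0<\tau\le\sigma_0$. Take $\psi$ as above, and write $P\psi=F_++F_-$, where $F_\pm\in H^1$ is singular only on the ray through $z_\pm$. Choose $\psi_\pm\in L^2$ with $P\psi_\pm-F_\pm$ smooth. Lemma \ref{reg} for the pair $(\pm P,\pm q-\tau|\xi|)$ shows that $z_0\notin\WF(\psi_\pm)$. Then $\phi=\psi-\psi_+-\psi_-$ is singular at $z_0$, while $P\phi$ is smooth. This is a contradiction.
\end{proof}

\begin{proof}[Proof of (iv) in Theorem \ref{analytic}]
Take $\phi$ from Lemma \ref{nonhypo}. Let $\tilde v=\zeta K_\pm\phi$ in $N_\pm$ and $\tilde v=0$ elsewhere. This is a solution of \eqref{trans} with $\eta=0$ and the smooth data $a_0[\Delta,\zeta]K_\pm\phi$ and $-P\phi$. It is not admissible, for $\ip{P\phi}\phi$ is real and Lemma \ref{smooth} would make $\phi$ smooth.

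Subtract from $\tilde v$ the admissible solution with the same data. The difference $v$ is a nonzero solution of the homogeneous problem. By (R2) it vanishes identically on no component of $\R^d\setminus\Gamma$.

Suppose that $E(f)=0$. Then $u_0$ is smooth up to $\Gamma$, so we can apply Green's second identity, without conjugation, to $u_0$ and $v$ on both sides. The terms on $\Gamma$ cancel by the transmission conditions. The term at infinity vanishes because both functions satisfy \eqref{rad}. Hence $f(v)=0$. Finally $v$ is analytic, so its zero set has measure zero.
\end{proof}

\section{Generic interfaces}

We now prove Theorem \ref{generic}. Apart from $\Gamma$, $p$ and $\Sigma$, the notation of this section is independent of the earlier ones. Let $\cS$ be the space of smooth embeddings of a fixed closed surface in $\R^3$; it is a Baire space. The existence of an escape function is an open condition, since $H_pq>0$ is required only on the compact set $\Sigma/\R_+$. So the issue is density.

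\subsection{The flow of asymptotic lines}

Let $Z=\Sigma/\R_+\subset S^*\Gamma$, and let $W$ be the vector field induced on $Z$ by $|\xi|H_p$. A point of $Z$ is a cooriented asymptotic direction. Over the region of negative curvature $Z$ is a fourfold covering, and the orbits of $W$ are the lifts of the asymptotic lines.

Call $\Gamma$ \emph{nondegenerate} if it has no planar points, $0$ is a regular value of $p$, and all zeros of $W$ are hyperbolic. This condition is open, and it is well known to be dense. To recall why, write $\Gamma$ locally as a graph $x_3=h(x_1,x_2)$, and let $\rho$ be the slope of $\ker\xi$. Then $Z=\{F=0\}$ with $F=h_{11}+2\rho h_{12}+\rho^2h_{22}$, and $W$ is a nonzero multiple of
\[
F_\rho(\p_1+\rho\p_2)-(F_1+\rho F_2)\p_\rho .
\]
The four quantities $F,F_\rho,F_1,F_2$ are independent linear functions of the $3$-jet of $h$. By transversality they generically have no common zero, the Hessian of $h$ never vanishes, and $0$ is a regular value of $(F,F_\rho,F_1+\rho F_2)$. At a zero, the linearization of the above field on $Z$ is then invertible, and its trace is $-F_2\ne0$. So the zero is hyperbolic.

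For nondegenerate $\Gamma$ the set $Z$ is a closed oriented surface, so ``left'' and ``right'' of an orbit make sense. The antipodal map $\iota(x,\xi)=(x,-\xi)$ preserves $p$ and the orientation of $S^*\Gamma$. It is therefore an orientation preserving involution of $Z$ without fixed points, and $\iota_*W=-W$. In particular $\iota$ maps no orbit to itself.

We use the following theorem \cite[Section 6]{CdV}, whose contact geometric form is due to Giroux \cite{Gi}: \emph{if $0$ is a regular value of $p$ and $W$ is Morse--Smale, then there is an escape function.} So Theorem \ref{generic} follows from the next result.

\begin{theorem}\label{MS}
The nondegenerate surfaces for which $W$ is Morse--Smale are dense in $\cS$.
\end{theorem}

\subsection{Moving one family of asymptotic lines}

Consider maps $x=(X,x_3)$ from an open set in the $(u,v)$-plane to $\R^2\times\R$, with $X$ a local diffeomorphism. Let $\nabla$ be the pull-back by $X$ of the flat connection, and put $B=\nabla dx_3$. Thus $B$ is the pull-back of the Hessian of the graph function $h$, and $\nabla B$ is totally symmetric. We assume that $B$ is nondegenerate. The coordinates $u,v$ are asymptotic coordinates exactly when
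\[
\cD(x):=(B_{uu},B_{vv})=0 .
\]
This is an underdetermined system for $x$.

A variation $\delta x=dx(\zeta)+we_3$, with $\zeta$ a vector field, gives $\delta B=\mathcal L_\zeta B+\nabla dw$. Put $\omega=2B\zeta+dw$ and $T^l_{ij}=\frac12B^{lk}\nabla_kB_{ij}$. The symmetry of $\nabla B$ gives
\[
\delta B_{ij}=\tfrac12(\nabla_i\omega_j+\nabla_j\omega_i)-T^l_{ij}(\omega_l-\p_lw).
\]
The substitution $\delta x\mapsto(\omega,w)$ and its inverse are differential operators. In the new unknowns the linearization of $\cD$ is a first order operator $E_x$. Its formal transpose acts on symmetric tensor densities $\sigma$ with $\sigma^{uv}=0$, by
\begin{equation}\label{Et}
E_x^t\sigma=-\big(\nabla_i\sigma^{il}+T^l_{ij}\sigma^{ij},\ \p_l(T^l_{ij}\sigma^{ij})\big).
\end{equation}

Say that $x$ is \emph{$n$-regular} at a point if the linear map $j^{n+1}\sigma\mapsto j^n(E^t_x\sigma)$ between jets at that point is injective. This is an open condition on a finite jet of $x$. Where it holds, the least squares left inverse of this map gives a differential operator $N_x$ with $N_xE_x^t=I$. Hence $E_xN_x^t=I$. So the linearization of $\cD$ has a differential right inverse whose coefficients are smooth functions of a finite jet of $x$. This device is taken from \cite[2.3.8]{Gr}.

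If $\cD(x)=0$, the condition $\sigma^{uv}=0$ is the same as $B_{ij}\sigma^{ij}=0$. In that case \eqref{Et} has a meaning independent of the parametrization. It can be written in the Cartesian coordinates $(x_1,x_2)$, as an operator on the bundle $\{h_{ij}\sigma^{ij}=0\}$. We call a point of negative curvature \emph{flexible} if, for some graph representation and some $n$, the asymptotic parametrizations are $n$-regular there. This is an open condition on the pair formed by the surface and the point.

\begin{lemma}\label{poly}
There is a nonzero polynomial $\Phi$ in finitely many derivatives $h_\alpha$, $|\alpha|\ge2$, such that every point of negative curvature of a graph at which $\Phi\ne0$ is flexible.
\end{lemma}

\begin{proof}
Where $h_{12}\ne0$ we use $\sigma^{11},\sigma^{22}$ as fibre coordinates. The matrix of $j^{n+1}\sigma\mapsto j^n(E^t_x\sigma)$ is then rational in the $h_\alpha$. It suffices to find one flexible point with $h_{12}\ne0$. For then some maximal minor is not identically zero, and we take for $\Phi$ its numerator multiplied by $h_{12}$.

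We first compute the kernel of $E_x^t$ in asymptotic coordinates. Write
\[
x_{uu}=a_1x_u+\beta x_v,\qquad x_{vv}=\gamma x_u+a_2x_v,\qquad x_{uv}=b_2x_u+b_1x_v+Me_3 ,
\]
so that $M=B_{uv}$. The $e_3$-components of $(x_{uu})_v=(x_{uv})_u$ and $(x_{vv})_u=(x_{uv})_v$ give $b_1=a_1-M_u/M$ and $b_2=a_2-M_v/M$. The $x_v$-component of the first identity then gives $(b_1/M)_u=(\beta M)_v/M^2$. Also
\[
\delta B_{uu}=2M\p_u\zeta^v+w_{uu}-a_1w_u-\beta w_v ,
\]
and symmetrically for $\delta B_{vv}$. Put $\sigma^{uu}=m_1/M$ and $\sigma^{vv}=m_2/M$. Transposing the terms with $\zeta$ gives $m_1=m_1(v)$ and $m_2=m_2(u)$. The terms with $w$ in $\delta B_{uu}$ then contribute
\[
m_1(b_1/M)_u+(\beta m_1/M)_v=(\beta m_1'+2\beta_vm_1)/M .
\]
So the remaining equation in $E^t_x\sigma=0$ is
\begin{equation}\label{app}
\beta m_1'(v)+2\beta_vm_1(v)+\gamma m_2'(u)+2\gamma_um_2(u)=0 .
\end{equation}
This is the classical equation of projective applicability.

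Suppose that $\beta\gamma\ne0$ at a point, which we take for the moment as origin. The principal part of \eqref{Et}, frozen there, is injective on homogeneous polynomials of degree $j\ge2$. Indeed its first two components force $\sigma^{uu}=c_1v^j$ and $\sigma^{vv}=c_2u^j$. Since $T^v_{uu}=-\beta$ and $T^u_{vv}=-\gamma$, the third forces $c_1=c_2=0$. So truncation maps the kernel of the jet map of order $n+1$ injectively into the kernel of the jet map of order $n$. These kernels therefore stabilize, and for large $n$ they are isomorphic to the space of formal power series solutions of \eqref{app}. In particular that space has finite dimension, and the point is flexible if it is zero.

For the example let $s=u+v$, and near $(u,v)=(1,0)$ put
\[
\beta=s,\qquad\gamma=\frac3{s^3},\qquad\mu_1=\frac{15}{4s^2}-\frac12,\qquad\mu_2=\frac3{4s^2}+\frac9{2s^4}.
\]
Consider Wilczynski's system $r_{uu}=\beta r_v+\mu_1r$, $r_{vv}=\gamma r_u+\mu_2r$ (see \cite{Fe}). Its integrability conditions, obtained from $r_{uuvv}=r_{vvuu}$, are
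\begin{gather*}
(2\mu_2+\gamma_u)_u=2\gamma\beta_v+\beta\gamma_v,\qquad(2\mu_1+\beta_v)_v=2\beta\gamma_u+\gamma\beta_u,\\
2\beta_v\mu_2+\beta(\mu_2)_v+(\mu_1)_{vv}=2\gamma_u\mu_1+\gamma(\mu_1)_u+(\mu_2)_{uu}.
\end{gather*}
They hold, the common values being $-3s^{-3}$, $-15s^{-3}$ and $\frac{27}2s^{-4}$. By Frobenius' theorem there are solutions $r_0,\dots,r_3$ whose data $(r,r_u,r_v,r_{uv})$ at $(1,0)$ form the standard basis of $\R^4$. Then $x=(r_1,r_2,r_3)/r_0$ is an asymptotic parametrization of a graph, with these $\beta$ and $\gamma$, and with $h_{12}=1$ at the base point.

The space of formal solutions of \eqref{app} is invariant under $\p_u-\p_v$. If it were nonzero, its complexification would contain an eigenvector $m_1=c_1e^{-\lambda v}$, $m_2=c_2e^{\lambda u}$. Then the entire function
\[
c_1s^4(2-\lambda s)+3c_2(\lambda s-6)e^{\lambda s}
\]
would vanish identically. Setting $s=0$ gives $c_2=0$, and then $c_1=0$. So the base point is flexible.
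\end{proof}

\begin{lemma}\label{S0}
Let $\cS_0$ be the set of nondegenerate surfaces for which every nonconstant orbit of $W$ passes over a flexible point. Then $\cS_0$ is open and dense in $\cS$.
\end{lemma}

\begin{proof}
Hyperbolic zeros have neighbourhoods which contain no complete nonconstant orbit, and these can be kept fixed under small perturbations. Every point of the compact complement flows in finite time, forwards or backwards, into the open set lying over flexible points. This persists under perturbation, so $\cS_0$ is open.

For density let $\Phi_1$ be an irreducible factor of $\Phi$, and let $n\geq2$ be the highest order of a derivative occurring in it. With $D_1,D_2$ the total derivatives, put
\[
\Theta=h_{22}(D_1\Phi_1)^2-2h_{12}D_1\Phi_1D_2\Phi_1+h_{11}(D_2\Phi_1)^2 .
\]
If $\Phi_1$ vanishes along an asymptotic arc, so does $\Theta$.

We claim that $\Phi_1$ does not divide $\Theta$. Substitute $h_\alpha=\lambda\xi^\alpha$ for $|\alpha|=n+1$. The coefficient of $\lambda^2$ in $\Theta$ is
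\[
(h_{22}\xi_1^2-2h_{12}\xi_1\xi_2+h_{11}\xi_2^2)\Big(\sum_{|\alpha|=n}\xi^\alpha\frac{\p\Phi_1}{\p h_\alpha}\Big)^2 .
\]
For generic $\xi\in\R^2$ the first factor is not a multiple of $\Phi_1$, and the sum is a nonzero polynomial of lower degree than $\Phi_1$. This proves the claim.

So $\{\Phi_1=\Theta=0\}$ is a finite union of submanifolds of codimension at least two in the jet space. Apply Thom's transversality theorem to each factor $\Phi_1$, in finitely many graph patches covering the surface. For a generic surface these sets are met at only countably many points. Then every asymptotic arc in the region of negative curvature contains a flexible point, for otherwise some factor $\Phi_1$ would vanish on a subarc.

Finally, every nonconstant orbit passes over that region. Indeed, along an orbit arc in $\{F=F_\rho=0\}$ only $\rho$ varies, and the point below the arc is then planar.
\end{proof}

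We now use the Nash--Gromov implicit function theorem \cite[2.3.2]{Gr}, in the following form. Let $\cD$ be a smooth nonlinear differential operator on an open subset of $\R^2$. Let $\mathcal A$ be a set of smooth maps defined by an open condition on a finite jet. Assume that on $\mathcal A$ the linearization of $\cD$ has a differential right inverse, with coefficients depending smoothly on a finite jet. Then there is a map $(x,g)\mapsto\cD_x^{-1}(g)\in\mathcal A$, defined near $\mathcal A\times\{0\}$ and continuous in the fine $C^\infty$ topologies, such that
\[
\cD(\cD_x^{-1}(g))=\cD(x)+g,\qquad\cD_x^{-1}(0)=x .
\]
Its value at a point depends only on the restrictions of $x$ and $g$ to the unit disc about that point.

\begin{lemma}\label{push}
Let $\Gamma$ be nondegenerate and let $z\in Z$ lie over a flexible point. Let $I$ be a sufficiently short open arc through $z$, transverse to $W$, with a coordinate $y$ which vanishes at $z$ and increases to the left. For every real $\psi\in C_c^\infty(I)$ there are surfaces $\Gamma_t$, defined for small $|t|$ and tending to $\Gamma$ in $\cS$ as $t\to0$, whose orbits are obtained from those of $W$ by the following rule:
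\begin{quote}
an orbit arriving at $y\in I$ continues from $y+t\psi(y)$, and an orbit arriving at $\iota(y+t\psi(y))$ continues from $\iota(y)$.
\end{quote}
The permitted length of $I$ is locally uniform in $\Gamma$.
\end{lemma}

The rule means that the orbits are unchanged outside four flow boxes, and that it describes the transition maps across these boxes. We call the modification a \emph{push} at $I$. Since $\iota$ preserves the orientation and reverses $W$, \emph{a push with $t\psi\ge0$ moves orbits to the left both at $I$ and at $\iota I$.}

\begin{proof}
Choose an asymptotic parametrization $x$ such that the orbit of $z$ lies over $v=0$, with $u$ increasing, and such that $v$ is a constant multiple of $y$ on $I$. After rescaling, $x$ is defined and $n$-regular on $(-9,9)^2$. We take $I$ so short that it lies over $(-1,1)^2$, and we may assume that $v=y$ on $I$. These choices can be made locally uniformly in $\Gamma$.

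Let $\theta\in C_c^\infty((-1,8))$ equal $1$ on $[1,7]$, and put
\[
\Psi_t(u,v)=(u,v+t\theta(u)\psi(v)),\qquad\tilde x_t=x\circ\Psi_t .
\]
Then $\cD(\tilde x_t)=(2t\theta'\psi\cdot M\circ\Psi_t,\,0)$. Let $g_t=-\cD(\tilde x_t)$ for $u<4$ and $g_t=0$ for $u\ge4$. This is smooth and supported in $[-1,1]^2$. As $t\to0$ we have $(\tilde x_t,g_t)\to(x,0)$ in the fine topology. So $x_t=\cD_{\tilde x_t}^{-1}(g_t)$ is defined for small $t$, and $x_t\to x$. It satisfies $\cD(x_t)=0$ for $u<4$, and by locality $x_t=\tilde x_t$ outside $[-2,2]^2$.

The map $x_t\circ\Psi_t^{-1}$ agrees with $x$ outside $[-2,2]^2$. It therefore defines a closed surface $\Gamma_t$, which tends to $\Gamma$. On $[-3,3]^2$ the map $x_t$ is an asymptotic parametrization of $\Gamma_t$. Its $u$-lines run from $x(-3,v)$ to $x(3,v+t\psi(v))$, and its $v$-lines run from $x(u,-3)$ to $x(u,3)$. Over this square $Z$ consists of four flow boxes, two for each family of lines, and the two are interchanged by $\iota$. Their transition maps are those stated.
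\end{proof}

\subsection{Proof of Theorem \ref{MS}}

We follow Peixoto's scheme, as presented in \cite[Ch.~4]{PdM}, and check that it can be carried out with pushes alone.

A \emph{connection} is an orbit joining two saddles, which may coincide. Its \emph{left successor} is the unstable separatrix of the final saddle which is followed by the orbits immediately to its left. A \emph{left circuit} is a cyclic sequence of connections, each the left successor of the previous one. Right circuits are defined likewise. A \emph{recurrent} orbit will mean a nonconstant, nonclosed orbit contained in its own $\alpha$- and $\omega$-limit sets.

We use four classical facts about smooth fields with hyperbolic zeros on a closed oriented surface; see \cite{Pe}, \cite[Ch.~4]{PdM} and \cite[Ch.~2]{NZ}.
\begin{itemize}
\item[(F1)] An $\omega$-limit set is a zero, a closed orbit or a circuit with its saddles, or else it contains a recurrent orbit.
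\item[(F2)] If a recurrent orbit meets an open transversal arc $J$, then it meets an embedded closed transversal all of whose points lie on orbits through $J$.
\item[(F3)] Let $C$ be a finite disjoint union of embedded closed transversals. An end point of an interval of the domain of the first return map to $C$ lies on a stable separatrix which does not meet $C$ again.
\item[(F4)] If there are no connections and no recurrent orbits, and all closed orbits are hyperbolic, then the field is Morse--Smale.
\end{itemize}
We note a consequence.
\begin{itemize}
\item[(F5)] In a component of $Z$ containing a zero, every open transversal arc which meets a recurrent orbit also meets a stable and an unstable separatrix.
\end{itemize}
Indeed, if the return map to the transversal in (F2) were defined everywhere, the component would be a torus without zeros. So (F3) applies, in both directions of time.

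\begin{lemma}\label{closing}
Let $\Gamma\in\cS_0$ have a recurrent orbit in a component $Z'$ of $Z$. If $Z'$ contains a zero, an arbitrarily small push creates a new connection and keeps the old ones. If $Z'$ contains no zero, an arbitrarily small push creates a closed orbit in $Z'$.
\end{lemma}

\begin{proof}
Take a closed transversal $C'$ from (F2). Move it by the flow so that it meets the recurrent orbit over a flexible point. Since $\iota$ has no fixed points, we can perturb $C'$ so that it crosses $\iota C'$ transversally, in finitely many points. The orbit meets $C'$ infinitely often over flexible points. Choose such an intersection $z\notin\iota C'$, and a short arc $I\subset C'$ about $z$ whose closure misses $\iota C'$ and all connections. Then $\iota I$ also misses all connections, so pushes at $I$ preserve them.

In a flow box about a crossing of $C'$ and $\iota C'$, both curves are graphs over the transverse variable. Replace them there by the maximum and the minimum of the two graphs, separated and smoothed. This gives a disjoint union $C$ of closed transversals which contains $I\cup\iota I$. Its first return map $R$ preserves the left direction. A push composes $R$ with a diffeomorphism of $C$. Take $\psi\ge0$ with $\psi=1$ near $z$, and let $t_0>0$ be small.

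Suppose that $Z'$ contains a zero. The recurrent orbit meets $I$ in points accumulating at $z$. So by (F5) there are points $y_u<y_s<y_u+t_0$ in the interval about $z$ where $\psi=1$, with $y_u$ on an unstable separatrix $\alpha$ and $y_s$ on a stable separatrix $\alpha'$. Neither separatrix is a connection.

Let $t$ increase from $0$. Follow the finitely many meetings of $\alpha$ with $C$ from its saddle up to $y_u$, and those of $\alpha'$ backwards from its saddle to $y_s$. As long as they are defined they move continuously, the former weakly to the left and the latter weakly to the right. If one of them ceases to be defined for some first $t\le t_0$, then by (F3) $\alpha$ or $\alpha'$ has become a connection. Otherwise let $y_u(t)$ and $y_s(t)$ be the continuations of $y_u$ and $y_s$, as points of departure from $C$. On the universal cover of their circle,
\[
y_u(t)\ge y_u+t,\qquad y_s(t)\le y_s .
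\]
So $y_u(t)=y_s(t)$ for some $t\le t_0$, and again there is a new connection.

Suppose that $Z'$ contains no zero. By (F3) the domain of $R$ in $Z'$ is a union of circles, so the continuation never stops. The orbit leaving $z$ returns to $I$ at a point $y_1$ with $0<|y_1|<t_0$ and $\psi(y_1)=1$. Push with $t$ of the sign opposite to that of $y_1$. By the same monotonicity this orbit closes for some $|t|\le t_0$.
\end{proof}

Now let $\cU\subset\cS_0$ be a nonempty open set. We must find a Morse--Smale field in it. We shrink $\cU$ so that the components of $Z$, the zeros and the separatrices can be followed continuously over $\cU$.

\medskip\noindent\emph{Step 1: preparation.}
Any closed orbit $\gamma$ can be made hyperbolic. Since $\iota\gamma\ne\gamma$, we can choose an arc $I$ over flexible points which meets $\gamma$ only at $y=0$, with $\iota I$ away from $\gamma$. A push with $\psi(y)=-y$ near $0$ replaces the return map $R$ near $\gamma$ by $(1-t)R$.

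By this remark, (F1) and Lemma \ref{closing}, we can produce a hyperbolic closed orbit in each component without zeros, one component at a time. We shrink $\cU$ so that these orbits persist. Such a component is a torus, and the complement of the closed orbit is an annulus. It therefore contains no recurrent orbit.

Call an unstable separatrix \emph{settled} if it converges to a sink or to a hyperbolic attracting closed orbit. This is an open condition. We shrink $\cU$ to a neighbourhood of a surface with the largest number of settled separatrices. Then the same separatrices are settled throughout $\cU$.

\medskip\noindent\emph{Step 2: in $\cU$, an unstable separatrix which converges to a closed orbit $\gamma$ is settled.}
On the side from which the separatrix approaches, $|R(y)|<|y|$ for small $y\ne0$. Make the push of Step 1 with small $t>0$. Then $\gamma$ becomes hyperbolic, and it attracts a one-sided neighbourhood which is independent of $t$. The separatrix still enters that neighbourhood. So it is settled for $\Gamma_t$, and hence throughout $\cU$.

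\medskip\noindent\emph{Step 3: in $\cU$ there are no circuits.}
Suppose that there is one. It has a return map $R$ on a half transversal $(0,y_0]$, where $y$ measures the distance from the circuit. This map is increasing, and $R(0+)=0$.

We may assume that $R(y_1)<y_1$ for some small $y_1$. Indeed, if $R$ is the identity near $0$, push one of the nearby closed orbits towards the circuit; such a push can be made away from the circuit. If $R(y)>y$ for some arbitrarily small $y$, replace the circuit by its image under $\iota$, whose return map is conjugate to $R^{-1}$.

Say that the circuit is a left one; the other case is symmetric. Make a small push to the left which displaces one of its connections $\alpha$. The arc $\iota I$ can be kept away from $\alpha$. It may meet another connection of the circuit, but it too moves orbits to the left. So the new return map $R_t$ is defined and increasing on $(0,y_1]$, with $R_t(0+)>0$ and $R_t(y_1)<y_1$. The separatrix $\alpha$ now meets $(0,y_1)$, and its successive returns converge to a fixed point of $R_t$. By Step 2 it is settled throughout $\cU$. This is absurd, since it was a connection.

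\medskip\noindent\emph{Step 4: all unstable separatrices are settled.}
Take $\Gamma\in\cU$ with the largest number of connections. By Lemma \ref{closing} it has no recurrent orbits in the components with zeros. By (F1) and Steps 2 and 3, each unstable separatrix is settled or is a connection.

Suppose that there is a connection, and follow its left successors. By Step 3 we arrive at a connection $\alpha$ whose left successor $\alpha'$ is settled. Push $\alpha$ slightly to the left, with $I\cup\iota I$ away from the closure of $\alpha'$, and $\iota I$ away from $\alpha$. Then $\alpha$ follows $\alpha'$ into the basin of its attractor and becomes settled. This contradicts Step 1.

So all unstable separatrices are settled, for every surface in $\cU$. In particular there are no connections. The closure of a settled separatrix contains no point of a recurrent orbit. Hence, by (F5) and Step 1, there are no recurrent orbits.

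\medskip\noindent\emph{Step 5: closed orbits.}
Let $\cU_n\subset\cU$ consist of the surfaces whose closed orbits of period at most $n$ are all hyperbolic. Since the zeros are hyperbolic, the union of the closed orbits of period at most $n$ is compact and upper semicontinuous in $\Gamma$. So $\cU_n$ is open.

To see that it is dense, fix $\Gamma\in\cU$. By compactness there are finitely many arcs $I_j$ as in Step 1, and compact intervals $J_j\subset I_j$, with the following properties for all nearby surfaces. The return map $R_j$ to $I_j$ is defined near $J_j$. The corresponding orbit segments miss $\iota I_j$. Every closed orbit of period at most $n$ gives a fixed point of some $R_j$ in $J_j$.

A push with $\psi=1$ near $R_j(J_j)$ replaces $R_j$ by $R_j+t$. By Sard's theorem, for almost every $t$ all fixed points of this map in $J_j$ are hyperbolic. That is an open condition, so we can treat the indices $j$ one after another. Thus $\cU_n$ is dense in $\cU$.

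By Baire's theorem $\bigcap_n\cU_n$ is not empty. By Step 4 and (F4), $W$ is Morse--Smale for every surface in this intersection. This proves Theorem \ref{MS}, and with it Theorems \ref{generic} and \ref{main}. \qed

\section*{Appendix: Tori of revolution}

Take a simple closed curve of positive curvature $\kappa$ in the half plane $\{(\rho,x_d):\rho>0\}$, and rotate it about the $x_d$-axis in $\R^d$. Assume that $\kappa\rho>d-3$, which is no restriction if $d=3$. Parametrize the curve by the angle $\theta$ of its exterior normal $(\cos\theta,\sin\theta)$. The principal curvatures of the resulting hypersurface are $\kappa$ and $\rho^{-1}\cos\theta$, the latter with multiplicity $d-2$. Write $\xi=(\xi_\theta,\xi')$ with $\xi'\in T^*S^{d-2}$. By \eqref{symbol},
\[
|\xi|^2p=(d-2)\frac{\kappa^2\cos\theta}\rho\,\xi_\theta^2+\frac{\kappa\rho+(d-3)\cos\theta}{\rho^3}\,|\xi'|^2 .
\]
So $p$ is a positive multiple of $p_1=n(\theta)^2\cos\theta\,\xi_\theta^2+|\xi'|^2$, with $n$ smooth and positive. For $q=n(\theta)\sin\theta\,\xi_\theta$ we find
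\[
H_{p_1}q=n^3(1+\cos^2\theta)\,\xi_\theta^2 .
\]
The set $\Sigma$ is not empty, and $\xi_\theta\ne0$ on it. Hence $q$ is an escape function. Reversing the normal only changes the signs of $p$ and $q$.

Theorem \ref{analytic} therefore applies to every body bounded by such tori and by strictly convex hypersurfaces, and to all small perturbations of such a body. If at least one torus is present, almost every point source produces ALR, and no source produces weak CALR.

\end{document}
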